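\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\sm}{\mathsf{m}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\Tr}{Tr}

\title[Negative boundary cosmological constants]{Liouville conformal field theory with negative boundary cosmological constants}
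\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the path integral of boundary Liouville theory when the boundary cosmological constants may be negative. For every $\gamma\in(0,2)$ and every compact bordered surface, we show that the threshold for convergence is $-\sqrt{\Lambda/\sin(\pi\gamma^2/4)}$, where $\Lambda$ is the bulk cosmological constant. Above the threshold, a correlation function is finite if and only if its boundary weights satisfy an explicit strengthening of the Seiberg bound. We also find the best constant in the exponential integrability of the isoperimetric ratio of Gaussian multiplicative chaos. The stronger bound is caused by bound states. We construct the boundary Hamiltonian and prove that its spectrum below $Q^2/4$ is the one predicted by Teschner, with the predicted multiplicities.
\end{abstract}

\maketitle

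\section{Introduction}

Let $\gamma\in(0,2)$ and $Q=\frac\gamma2+\frac2\gamma$. Let $\phi$ be a Gaussian free field (GFF) with Neumann boundary condition on a compact surface $\Sigma$, possibly with logarithmic singularities. The theory of Gaussian multiplicative chaos (GMC) \cite{Kahane,DS} attaches to $\phi$ an area measure and a boundary length measure,
$$
A_\phi=\lim_{\epsilon\to0}\epsilon^{\frac{\gamma^2}{2}}e^{\gamma\phi_\epsilon}\,\dd v,\qquad
L_\phi=\lim_{\epsilon\to0}\epsilon^{\frac{\gamma^2}{4}}e^{\frac\gamma2\phi_\epsilon}\,\dd\ell ,
$$
where $\phi_\epsilon$ is the average on a circle or half-circle of radius $\epsilon$. To define boundary Liouville theory, one adds to $\phi$ a constant $c$ distributed according to Lebesgue measure, and weights the result by
\begin{equation}\label{weight}
\exp\Big(-\Lambda A_{\phi+c}(\Sigma)-\int_{\partial\Sigma}\mu_B\,\dd L_{\phi+c}\Big).
\end{equation}
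Here $\Lambda>0$ and the piecewise constant function $\mu_B$ are the bulk and boundary cosmological constants.

Much is known when $\mu_B\geq0$. The theory was constructed on the disk by Huang, Rhodes and Vargas \cite{HRV}, and its structure constants were computed by Ang, Remy, Sun and Zhu \cite{ARS,ARSZ}. Wu proved the bootstrap formula for the annulus \cite{Wu}. Guillarmou, Rhodes and Wu established Segal's axioms on general surfaces \cite{GRW1} and, for $\gamma<\sqrt2$, diagonalized the boundary Hamiltonian \cite{GRW2}.

In physics the sign of $\mu_B$ plays no special role. Fateev, Zamolodchikov and Zamolodchikov \cite{FZZ} write $\mu_B=\sqrt{\Lambda/\sin(\pi\gamma^2/4)}\cos\theta$ and obtain formulas that are analytic in $\theta$. Teschner \cite{Teschner} predicted in 2000 that the boundary Hamiltonian acquires a discrete spectrum when the angles $\theta$ are large enough. This requires a negative cosmological constant, so it is not seen in the constructions above.

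Whether the path integral exists for negative $\mu_B$ is a question that arose in \cite{GRW1} and was formulated in terms of GMC by Yulai Huang \cite{Yulai}. For a constant $\mu_B<0$, the maximum of \eqref{weight} over $c$ is $\exp(\mu_B^2\,\cI_\phi/4\Lambda)$, where
$$
\cI_\phi=\frac{L_\phi(\partial\Sigma)^2}{A_\phi(\Sigma)}
$$
is the \emph{isoperimetric ratio}. One therefore needs exponential moments of $\cI_\phi$. The paper \cite{Yulai} treats an analogue in which both measures live on the same square, and finds the tail exponent up to an arbitrarily small error. Polynomial moments of bulk/boundary quotients were studied by Yichao Huang \cite{Yichao}. Exact formulas give more in a few special geometries \cite{AG,ARS,ARSZ}. For instance, on the disk with one bulk insertion, $\cI_\phi$ has a Gamma law after a polynomial reweighting \cite{ARS}.

In this paper we answer the question on every surface and for arbitrary insertions within the Seiberg bounds. We also prove Teschner's prediction for the spectrum below $Q^2/4$.

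\textit{Conventions and notations.}
A shift of $c$ reduces \eqref{weight} to $\Lambda=1$ and replaces $\mu_B$ by $\mu_B/\sqrt\Lambda$, so we take $\Lambda=1$. We put
$$
\mu_c=\frac1{\sqrt{\sin(\pi\gamma^2/4)}},\qquad \Delta_\beta=\frac\beta2\Big(Q-\frac\beta2\Big),\qquad w(c)=1+|c| .
$$
The Dirichlet energy is $\cE_U(f)=\frac1{2\pi}\int_U|\nabla f|^2$, and $U$ is omitted when it is the whole domain. Inequalities between pairs or functions are understood pointwise. Constants $C$ may change from line to line.

\subsection{Setup and main results}

Let $\Sigma$ be a compact connected Riemann surface with nonempty boundary. Fix finitely many distinct interior points $z_i$ with weights $\alpha_i<Q$, and distinct boundary points $x_j$ with weights $\beta_j<Q$. Zero and negative weights are allowed. Let $\mu_B$ be a real function that is constant on each component of $\partial\Sigma\setminus\{x_j\}$, with values $\mu_j^-,\mu_j^+$ on the two sides of $x_j$.

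Choose a conformal metric $g$ in which each boundary circle has a \emph{collar} isometric to a flat cylinder and containing no $z_i$. Let $X$ be the Neumann GFF, normalized to have mean zero against a smooth probability density that vanishes on the collars. Let $G$ be its covariance and $K_g$ the scalar curvature, and set
$$
\phi=X+\sum_i\alpha_iG(z_i,\cdot)+\sum_j\frac{\beta_j}{2}G(x_j,\cdot)-\frac{Q}{4\pi}\int_\Sigma G(y,\cdot)K_g(y)\,\dd v(y).
$$
For a Borel set $U$, the potential is
$$
V^{\mu_B}_U(\phi)=A_\phi(U)+\int_{U\cap\partial\Sigma}\mu_B\,\dd L_\phi ,
$$
and we omit $U$ when $U=\Sigma$. After the usual Girsanov transform \cite{HRV,GRW1}, the correlation function is a finite positive constant times
\begin{equation}\label{corr}
Z(\mu_B)=\int_\R e^{sc}\,\E\big[e^{-V^{\mu_B}(\phi+c)}\big]\,\dd c,\qquad s=\sum_i\alpha_i+\frac12\sum_j\beta_j-Q\chi(\Sigma).
\end{equation}
Another conformal metric, or another normalization of $X$, only changes this constant. This is again Girsanov's theorem, and it does not involve the sign of $\mu_B$.

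Put $\theta(a)=\arccos(a/\mu_c)\in[0,\pi)$ for $-\mu_c<a\leq\mu_c$, and $\theta(a)=0$ for $a\geq\mu_c$. Define
$$
\beta_*(\mu_1,\mu_2)=2Q-\frac{2}{\pi\gamma}\big(\theta(\mu_1)+\theta(\mu_2)\big).
$$
We always have $\beta_*>\gamma$, and $\beta_*>Q$ when $\mu_1,\mu_2\geq0$.

\begin{theorem}\label{main}
Let $\gamma\in(0,2)$ and $s>0$.
\begin{itemize}
\item[(i)] If $\min\mu_B>-\mu_c$, then $Z(\mu_B)$ is finite if and only if
\begin{equation}\label{seiberg}
\beta_j<\beta_*(\mu_j^-,\mu_j^+)\quad\text{for all }j .
\end{equation}
\item[(ii)] If $\min\mu_B<-\mu_c$, then $Z(\mu_B)=\infty$.
\end{itemize}
\end{theorem}

Since $Z$ is a Laplace transform in the values of $\mu_B$, it is holomorphic wherever their real parts lie in the domain given by (i). Exact formulas known for $\mu_B>0$ therefore continue to this domain as formulas for convergent path integrals.

The second result is a sharp isoperimetric inequality for GMC. It does not require $s>0$. The function $f$ is included so that it covers the plain Neumann GFF in any smooth conformal metric.

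\begin{theorem}\label{iso}
Let $\bar\beta$ be the largest of $\gamma$ and the weights $\beta_j$, and let
$$
\lambda_*=\frac{\cos^2\big(\frac{\pi\gamma}{4}(\bar\beta-\gamma)\big)}{4\sin(\pi\gamma^2/4)} .
$$
For every smooth function $f$ on $\Sigma$, the expectation $\E[\exp(\lambda\,\cI_{\phi+f})]$ is finite for $\lambda<\lambda_*$ and infinite for $\lambda>\lambda_*$. Equivalently,
$$
\limsup_{x\to\infty}\frac1x\ln\P(\cI_{\phi+f}>x)=-\lambda_* .
$$
\end{theorem}

The constant does not depend on the topology, the moduli or the bulk insertions. It has a phase transition when a boundary weight crosses $\gamma$.

The third result explains \eqref{seiberg}. For $\mu=(\mu_1,\mu_2)$, let $(T^\mu_t)_{t\geq0}$ be the Feynman--Kac semigroup of the field on a strip of width $\pi$ whose sides carry the constants $\mu_1$ and $\mu_2$. It is defined in \eqref{FK}. Let $\mathsf p(N)$ be the number of partitions of $N$, with $\mathsf p(0)=1$.

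\begin{theorem}\label{spec}
The operator $T_1^\mu$ is bounded if and only if $\mu_1,\mu_2\geq-\mu_c$. Suppose that $\mu_1,\mu_2>-\mu_c$ and write $\beta_*=\beta_*(\mu_1,\mu_2)$.
\begin{itemize}
\item[(i)] There is a self-adjoint operator $H_\mu$ such that $e^{-tH_\mu}=e^{-tQ^2/4}\,T^\mu_t$.
\item[(ii)] The spectrum of $H_\mu$ in $(-\infty,Q^2/4)$ consists of those numbers
$$
\Delta_{\beta_*+n\gamma}+N,\qquad n,N\in\{0,1,2,\dots\},\quad \beta_*+n\gamma<Q,
$$
that are smaller than $Q^2/4$. They are eigenvalues, and each pair $(n,N)$ contributes $\mathsf p(N)$ to the multiplicity.
\item[(iii)] The essential spectrum of $H_\mu$, and the unitary equivalence class of its absolutely continuous part, do not depend on $\mu$.
\end{itemize}
\end{theorem}

The levels and multiplicities in (ii) are those of the Verma modules predicted in \cite[Section 8.2]{Teschner}. We do not construct the Virasoro action, nor the descendant states expected above $Q^2/4$. We also leave open the finiteness of $Z(\mu_B)$ when $\min\mu_B=-\mu_c$.

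\subsection{Organization of the paper}

Section \ref{sec2} introduces the strip semigroup and a notion of stability for boundary points, and describes the strategy. Section \ref{sec3} relates stability to integrability on a half-disk. Section \ref{sec4} is the main step. It shows that integrability on a surface is a local property of its boundary points, up to an arbitrarily small change of $\mu_B$. In Section \ref{sec5} we prove a trace formula from Wu's annulus formula, the only exact formula that we use. The three theorems are deduced in Section \ref{sec6}. The Appendix contains two elementary lemmas and the classical results used along the way.

\section{Background and heuristics}\label{sec2}

\subsection{Chaos measures}

We use the following standard facts \cite{DS,HRV,BP}. The measures $A_\phi$ and $L_\phi$ are local functions of the field. The first does not charge a fixed smooth curve, and the second does not charge a fixed point. For continuous $f$ we have $A_{\phi+f}=e^{\gamma f}A_\phi$ and $L_{\phi+f}=e^{\gamma f/2}L_\phi$. Both measures are preserved by the conformal change of coordinates $\phi\mapsto\phi\circ\psi+Q\ln|\psi'|$. When all weights are less than $Q$, the total masses have a finite moment of some positive order. The mass of a nonempty open set or arc has all negative moments.

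A small increase of the boundary constants absorbs several kinds of error at once.

\begin{lemma}\label{slack}
Let $\mu<\mu'$ be boundary functions taking finitely many values. There exist $b>0$ and $\epsilon\in(0,1)$ such that
$$
(1-\epsilon)V^\mu_U(\phi+f-b)+\epsilon A_\phi(U)\leq V^{\mu'}_U(\phi)
$$
for every field $\phi$, every set $U$, and every continuous $f$ with $|f|\leq\epsilon$ on $U$.
\end{lemma}

\begin{proof}
Choose $b>0$ so small that $e^{-\gamma b/2}\mu<\mu'$. For $\epsilon=0$, the coefficients of $\dd A_\phi$ and $\dd L_\phi$ on the left are strictly smaller than those on the right. This remains true for small $\epsilon>0$.
\end{proof}

\subsection{Half-disks}

The \emph{type} of a point $x\in\partial\Sigma$ is the triple $(\beta,\mu_1,\mu_2)$ formed by its weight and the values of $\mu_B$ on its two sides. An unmarked point has weight $0$. Only finitely many types occur.

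Let $\D_+=\{|z|<1,\ \operatorname{Im}z\geq0\}$. A \emph{half-disk} is a set $D=x+r\D_+$, written in the flat coordinate of a collar, with $x\in\partial\Sigma$. We require that its closure be embedded in the collar and contain no marked point other than $x$. Harmonic functions on $\D_+$ always satisfy the Neumann condition on the diameter. Let $Y$ be the GFF on $\D_+$ with Dirichlet condition on the arc and Neumann condition on the diameter.

The Markov property gives $X(x+r\,\cdot)=X_D+\fh_D$, where $X_D$ has the law of $Y$ and $\fh_D$ is harmonic. For disjoint half-disks, the fields $X_D$ are mutually independent. They are also independent of the rest of the field, which determines all the $\fh_D$ and the field outside the half-disks. In the coordinate of $\D_+$, the field $\phi$ becomes
\begin{equation}\label{local}
X_D-\beta\ln|\cdot|+\fh_D+f_D ,
\end{equation}
where $\beta$ is the weight of $x$. The deterministic function $f_D$ is harmonic, by our choice of $g$ and of the normalization of $X$.

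\subsection{The strip}

Let $B$ be a Brownian motion with $\E[B_t^2]=2t$. Let $(\varphi_n)_{n\geq1}$ be independent Ornstein--Uhlenbeck processes, independent of $B$, with stationary covariance $e^{-n|t|}$. On $[0,\infty)\times[0,\pi]$ define
$$
\Phi(t,y)=c+B_t+\sum_{n\geq1}\sqrt{2/n}\;\varphi_n(t)\cos(ny).
$$
The Markov process $\xi_t=(c+B_t,\varphi(t))$ is reversible for $\sm=\dd c\otimes\mathcal N(0,1)^{\otimes\mathbb N}$. We write $\E_\xi$ when it starts from $\xi$. We write $\E_c$ when $c$ is fixed and $\varphi$ is stationary.

For an interval $I$, let $A_I$, $L_I$ and $V^\mu_I$ be the area, the total boundary length and the potential of $I\times[0,\pi]$. The constant $\mu_1$ sits on $y=0$ and $\mu_2$ on $y=\pi$. For $f\geq0$ put
\begin{equation}\label{FK}
T^\mu_tf(\xi)=\E_\xi\big[e^{-V^\mu_{[0,t]}(\Phi)}f(\xi_t)\big],\qquad T^\mu=T^\mu_1 .
\end{equation}
Operator norms refer to $L^2(\sm)$ and may be infinite.

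The transition density $k_t^\circ$ of $\xi$ with respect to $\sm$ is a heat kernel times a product of Mehler kernels. It is almost everywhere positive. The integral of $k^\circ_{t/2}(\xi,\xi')^2$ over all variables except $c$ equals
\begin{equation}\label{zt}
\zeta_t=(4\pi t)^{-1/2}\prod_{n\geq1}(1-e^{-nt})^{-1}.
\end{equation}
The operators $T^\mu_t$ form a semigroup. They have symmetric kernels $k^\mu_t$ with values in $(0,\infty]$, which decrease when $\mu$ increases.

Let $h$ be the Neumann GFF on the upper half-plane with mean zero on the unit half-circle. On $\D_+$ we have $h=Y+\fh$, where $\fh$ is harmonic and independent of $Y$. Fix $\beta<Q$ and set, here and below,
$$
p=\frac{Q-\beta}{2}>0 .
$$
The change of coordinates $z=e^{-t+iy}$ turns $c+h-\beta\ln|\cdot|$ into
$$
\Phi^\beta(t,y)=\Phi(t,y)-2pt
$$
under $\P_c$, with $\fh(z)=\sum_n\sqrt{2/n}\,\varphi_n(0)\operatorname{Re}z^n$. We thus identify $\xi_0$ with the harmonic function $c+\fh$. Define
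\begin{equation}\label{Psi}
\Psi_{\beta,\mu}(\xi)=e^{-pc}\,\E_\xi\big[e^{-V^\mu_{[0,\infty)}(\Phi^\beta)}\big]\in(0,\infty].
\end{equation}
The density $e^{-pB_t-p^2t}$ gives $B$ the drift $-2p$. Hence, by the Markov property,
\begin{equation}\label{eigen}
T^\mu_t\Psi_{\beta,\mu}=e^{p^2t}\,\Psi_{\beta,\mu}.
\end{equation}

\begin{definition}
A type $(\beta,\mu)$ is \emph{stable} if $\|T^\mu\|\leq e^{p^2}$.
\end{definition}

\subsection{Heuristics}

A punctured neighborhood of a boundary point is conformally a half-strip. If the point has weight $\beta$, a piece of length $t$ of this half-strip contributes $e^{-p^2t}T^\mu_t=e^{-t(H_\mu-\Delta_\beta)}$. The path integral should therefore converge near the point when $\Delta_\beta$ lies below the spectrum of $H_\mu$. This suggests that $Z$ is finite when all boundary points are stable.

The difficulty is to combine local estimates without losing a constant. Kahane's convexity inequality does not apply to \eqref{weight}. Moreover, the tail of $\cI_\phi$ is exactly exponential, so Hölder's inequality with a fixed exponent would move the threshold.

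We proceed as follows. Cover most of the boundary by disjoint half-disks. Conditioning on the field outside them costs the exponential of a quadratic form in $X$, whose norm is not small. However, this form essentially sees only the part of $\nabla X$ at a distance from $\partial\Sigma$ comparable to the radii. Coverings at very different scales see disjoint regions, so an average over many scales has small norm. Averaging over partitions is familiar from the sliding method of Conlon, Lieb and Yau \cite{CLY}.

\section{Integrability on the strip}\label{sec3}

In this section we show that stability is almost equivalent to integrability on a half-disk.

\begin{proposition}\label{schur}
Suppose that $\Psi_{\beta,\mu}<\infty$ almost everywhere. Then $\|T^\mu_t\|\leq e^{p^2t}$ for all $t$, and $e^{p^2}$ is not an eigenvalue of $T^\mu$.
\end{proposition}

\begin{proposition}\label{uniform}
If $(\beta,\mu)$ is stable and $\mu'>\mu$, then
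$$
\sup_{c\in\R}\E_c\big[e^{-V^{\mu'}_{[0,\infty)}(\Phi^\beta)}\big]<\infty .
$$
\end{proposition}

\subsection{Proof of Proposition \ref{schur}}

The argument is the one behind the Allegretto--Piepenbrink theorem for Schrödinger operators. Write $\Psi=\Psi_{\beta,\mu}$ and $T=T^\mu$. The norm bound follows from \eqref{eigen} and the Schur test. In particular, $T=(T^\mu_{1/2})^2$ is a bounded nonnegative operator.

Suppose that $e^{p^2}$ is an eigenvalue. It equals $\|T\|$, so by the Perron--Frobenius theorem it is simple and has an eigenfunction $u>0$. For $k\geq1$, the function $v_k=\min(\Psi,ku)$ belongs to $L^2(\sm)$ and satisfies $Tv_k\leq e^{p^2}v_k$. Pairing with $u$ shows that equality holds, so $v_k=a_ku$ for some constant $a_k$.

For large $k$ the set $\{\Psi<ku\}$ has positive measure. Then $a_k<k$, which forces $\Psi=a_ku\in L^2(\sm)$. This is impossible, because Fatou's lemma gives $\liminf_{c\to-\infty}e^{pc}\Psi(c,\varphi)\geq1$. \qed

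\subsection{Estimates for the transfer operator}

For a nonnegative functional $F$ of $\Phi$ on $[0,1]\times[0,\pi]$, put
$$
K[F]f(\xi)=\E_\xi[F\,f(\xi_1)].
$$

\begin{lemma}\label{key}
Suppose that $T^\mu$ is bounded and $\mu'>\mu$. There are $C,r<\infty$ such that, for all $F\geq0$,
$$
\big\|K\big[Fe^{-V^{\mu'}_{[0,1]}}\big]\big\|\leq C\sup_c\E_c\big[F^re^{-A_{[0,1]}}\big]^{1/r}.
$$
\end{lemma}

\begin{proof}
Let $f,g\geq0$, and let $\bar f(c),\bar g(c)$ be their $L^2$ norms in the variable $\varphi$. The correlation of $\varphi_n(0)$ and $\varphi_n(1)$ is $e^{-n}\leq\frac12$. Applying \eqref{nelson} to $f^{4/3}$ and $g^{4/3}$, conditionally on $B_1$, we get
$$
\E_c\big[(f(\xi_0)g(\xi_1))^{4/3}\big]^{3/4}\leq\bar f(c)\,\E[\bar g(c+B_1)^2]^{1/2}.
$$
The integral of the right side over $c$ is at most $\|f\|\|g\|$. Hölder's inequality then gives
\begin{equation}\label{L4}
\|K[F]\|\leq\sup_c\E_c[F^4]^{1/4}.
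\end{equation}
It also gives $\|K[F_1^{1-\epsilon}F_2^\epsilon]\|\leq\|K[F_1]\|^{1-\epsilon}\|K[F_2]\|^\epsilon$. By Lemma \ref{slack},
$$
Fe^{-V^{\mu'}_{[0,1]}}\leq\big(e^{-V^\mu_{[0,1]}(\Phi-b)}\big)^{1-\epsilon}\big(F^{1/\epsilon}e^{-A_{[0,1]}}\big)^\epsilon .
$$
The operator associated with the first bracket is conjugate to $T^\mu$ by a translation of $c$. Applying \eqref{L4} to the second bracket proves the lemma with $r=4/\epsilon$.
\end{proof}

The next lemma is an exponentially weighted bound in the spirit of Agmon and Combes--Thomas.

\begin{lemma}\label{radius}
Suppose that $(\beta,\mu)$ is stable and $\mu'>\mu$. Let $R=e^{-pB_1-p^2}$ and $V=V^{\mu'}_{[0,1]}(\Phi)$. Then $\widetilde T=K[Re^{-V}]$ is bounded and has spectral radius at most $1$.
\end{lemma}

\begin{proof}
Write
$$
\widetilde T=K[R\min(e^{-V},1)]+K[F],\qquad F=R\,(e^{-V}-1)_+ .
$$
The first operator is a contraction, because it is dominated by the Markov operator $K[R]$, which preserves $\sm$.

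We claim that $K[F]$ is compact. Let $E_M=\{F\leq M,\ |c|\leq M\}$. The kernel of $K[F\one_{E_M}]$ is at most $M\one_{|c|\leq M}k^\circ_1$, so this operator is Hilbert--Schmidt by \eqref{zt}. The remainder is $K[F_Me^{-V}]$, where
$$
F_M=R\,(1-e^V)_+\one_{E_M^c}\leq R .
$$
Fix $B$ and $\varphi$. As a function of $c$, the potential has the form $a_1e^{\gamma c}+a_2e^{\gamma c/2}$ with $a_1>0$. It is bounded below, tends to $0$ at $-\infty$, and tends to $+\infty$ at $+\infty$. Hence $\sup_cF_M\to0$ almost surely as $M\to\infty$. By Lemma \ref{key} and dominated convergence, the remainder tends to $0$ in norm. This proves the claim.

Suppose that the spectral radius exceeds $1$. By the Fredholm alternative, $\widetilde T^*g=\lambda g$ for some nonzero $g\in L^2(\sm)$ and some $|\lambda|>1$. At the level of kernels, $\widetilde T^*=e^{-p^2}e^{-pc}\,T^{\mu'}e^{pc}$. So $u=e^{pc}g$ satisfies
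$$
\lambda e^{p^2}u=(T^{\mu'}e^{pc})\,g .
$$
The operator $e^{pc}T^{\mu'}$ is bounded, by Lemma \ref{key} with $F=e^{pc}$ and the negative moments of the area. Its adjoint $T^{\mu'}e^{pc}$ is then bounded too, and so $u\in L^2(\sm)$. Thus $\lambda e^{p^2}$ is an eigenvalue of $T^{\mu'}$. This contradicts $\|T^{\mu'}\|\leq\|T^\mu\|\leq e^{p^2}$.
\end{proof}

\subsection{Proof of Proposition \ref{uniform}}

All masses in this proof are those of $\Phi^\beta$. Let $\nu$ be the smallest integer $n\geq1$ such that $L_{[n,\infty)}^2\leq A_{[0,1]}$. It does not depend on $c$.

Take $c=0$. Then $L_{[n,\infty)}$ is $e^{\frac\gamma2(B_n-2pn)}$ times a copy of $L_{[0,\infty)}$ independent of $B_n$. Hence $\E_0[L_{[n,\infty)}^a]$ decays exponentially in $n$ when $a>0$ is small. Using the negative moments of $A_{[0,1]}$, we find $\eta>0$ such that
\begin{equation}\label{nutail}
\P(\nu\geq n)\leq Ce^{-\eta n}.
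\end{equation}

Choose $\mu<\mu''<\mu'$. Let $b,\epsilon$ be given by Lemma \ref{slack} for $\mu''<\mu'$, and let $\widetilde T$ be the operator of Lemma \ref{radius} for $\mu''$. By the definition of $\nu$,
$$
V^{\mu'}_{[\nu,\infty)}\geq-CA_{[0,1]}^{1/2}\geq-\epsilon A_{[0,1]}-C .
$$
Consequently, for every constant $f\in[-\epsilon,\epsilon]$,
$$
V^{\mu'}_{[0,\infty)}(\Phi^\beta)\geq(1-\epsilon)V^{\mu''}_{[0,\nu]}(\Phi^\beta+f-b)-C .
$$
We average over $f$. With $I=[c-b-\epsilon,c-b+\epsilon]$, this gives
\begin{equation}\label{sumn}
\E_c\big[e^{-V^{\mu'}_{[0,\infty)}}\big]\leq C\sum_{n\geq1}\int_I\E_{c'}\big[e^{-(1-\epsilon)V^{\mu''}_{[0,n]}}\one_{\nu=n}\big]\,\dd c' .
\end{equation}

Let $W_n=w(c'-c+B_n-2pn)$. By Girsanov's theorem and the Markov property,
$$
\int_I\E_{c'}\big[e^{-V^{\mu''}_{[0,n]}}W_n^{-1}\big]\,\dd c'=\big\langle\one_I,\widetilde T^n\big(w(\cdot-c)^{-1}\big)\big\rangle\leq C\|\widetilde T^n\| .
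$$
By \eqref{nutail} and the Cauchy--Schwarz inequality,
$$
\int_I\E\big[W_n^{1/\epsilon}\one_{\nu=n}\big]\,\dd c'\leq Cn^{1/\epsilon}e^{-\eta n/2}.
$$
Hölder's inequality therefore bounds the $n$-th term of \eqref{sumn} by $C\|\widetilde T^n\|^{1-\epsilon}ne^{-\epsilon\eta n/2}$, uniformly in $c$. By Lemma \ref{radius}, $\|\widetilde T^n\|$ grows subexponentially, so the series converges. \qed

\section{Localization on the boundary}\label{sec4}

We return to the field $\phi$ on $\Sigma$. No condition on $s$ is needed in this section.

\begin{proposition}\label{necessary}
Suppose that $\E[e^{-V^{\mu_B}(\phi+c)}]<\infty$ for almost every $c$. Then $\Psi_{\beta,\mu}<\infty$ almost everywhere, for the type $(\beta,\mu)$ of every boundary point.
\end{proposition}

\begin{theorem}\label{localization}
Suppose that the type of every boundary point is stable, and let $\delta>0$. There exists $q>1$ such that, for every $k\geq0$,
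\begin{equation}\label{Lq}
\big\|e^{-V^{\mu_B+\delta}(\phi+c)}\big\|_{L^q(\P)}\leq C_k\min(1,e^{-kc}),\qquad\forall c\in\R .
\end{equation}
\end{theorem}

\subsection{Proof of Proposition \ref{necessary}}

Let $D$ be a half-disk centered at the given point, and condition on everything except $X_D$. The potential outside $D$ is finite and measurable for this conditioning. Hence the conditional expectation of $e^{-V^{\mu_B}_D(\phi+c)}$ is finite $\dd c\otimes\P$-almost everywhere. By \eqref{local} and \eqref{Psi}, this means that $\Psi_{\beta,\mu}$ is finite at the point $c+\fh_D+f_D$. It remains to show that the law of this point under $\dd c\otimes\P$ is equivalent to $\sm$.

Take a slightly larger concentric half-disk $D'$, and use the coordinate of $D$. Modulo constants, each of $\phi+\beta\ln|\cdot|$ and $h$ is the sum of the Dirichlet--Neumann GFF of $D'$ and an independent harmonic function on $D'$. Multiply that function by a cutoff equal to $1$ near $\overline D$ and apply the Cameron--Martin theorem. It follows that the two fields have equivalent laws near $\overline D$, modulo constants. The same then holds for their harmonic parts $\fh_D+f_D$ and $\fh$. The constant mode is distributed according to Lebesgue measure because $c$ is. \qed

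\subsection{Proof of Theorem \ref{localization}}

For $j=1,\dots,5$, let $V^j$ be the potential with boundary function $\mu^{(j)}=\mu_B+j\delta/5$. Fix an integer $m\geq1$ with $\|\mu^{(2)}\|_\infty\leq m\delta/5$, and put $\rho=1-\frac1{12m}$. The \emph{core} of $D=x+r\D_+$ is $D^\rho=x+\rho r\D_+$. A \emph{packing} is a finite family of disjoint half-disks.

Fix a smooth cutoff $\chi_0$ that equals $1$ on $\{|z|\leq\rho\}$ and has compact support in the unit disk. For a harmonic function $u$ on $\D_+$, put
$$
Su=\chi_0\,(u-u(0)).
$$
This is an element of the Cameron--Martin space of $Y$. We extend $S$ to $H^1(\D_+)/\R$ by first projecting orthogonally on harmonic functions. The functions $\operatorname{Re}z^n$, $n\geq1$, form an orthogonal basis of the harmonic subspace, and $\cE(S\operatorname{Re}z^n)$ decays geometrically. Hence $S$ is Hilbert--Schmidt.

\medskip
\noindent\emph{Step 1: one half-disk.}
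We claim that there is $\kappa<\infty$, the same for all half-disks $D$, such that
\begin{equation}\label{onedisk}
\E\big[e^{-V^2_{D^\rho}(\phi+c)}\,\big|\,\fh_D\big]\leq C_D\,e^{\kappa\,\cE(S\fh_D)},\qquad\forall c\in\R .
\end{equation}

Let $(\beta,\mu)$ be the type of the center of $D$. The set $\rho\D_+$ corresponds to the half-strip $t>t_0$, where $t_0=-\ln\rho$. The field $\Phi^\beta(t_0+\cdot)$ is a copy of $\Phi^\beta$ plus an independent constant. So Proposition \ref{uniform} gives
$$
\sup_c\E\big[\exp\big(-V^1_{\rho\D_+}(Y+\fh-\beta\ln|\cdot|+c)\big)\big]<\infty .
$$
Let $\epsilon_1$ be given by Lemma \ref{slack} for $\mu^{(1)}<\mu^{(2)}$. The event $\{\sup_{\rho\D_+}|\fh|\leq\epsilon_1\}$ has positive probability and is independent of $Y$. Restricting the expectation to this event, we obtain
$$
\sup_c\E\big[\exp\big(-q_1V^2_{\rho\D_+}(Y-\beta\ln|\cdot|+c)\big)\big]<\infty,\qquad q_1=\frac1{1-\epsilon_1}.
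$$
By \eqref{local}, on $\rho\D_+$ the field $\phi+c$ equals
$$
X_D-\beta\ln|\cdot|+S\fh_D+Sf_D+c',\qquad c'=c+\fh_D(0)+f_D(0).
$$
Apply \eqref{CM} with the shift $S\fh_D+Sf_D$, whose energy is at most $2\cE(S\fh_D)+2\cE(Sf_D)$. This proves \eqref{onedisk} with $\kappa=1/(q_1-1)$.

\medskip
\noindent\emph{Step 2: choice of the packings.}
Let $\epsilon$ be given by Lemma \ref{slack} for $\mu^{(3)}<\mu^{(4)}$, and put $\eta=\epsilon/(8\kappa)$. Lemma \ref{ehrling} provides $\tau\in(0,1)$ such that
\begin{equation}\label{deep}
\cE(Sf)\leq\eta\,\cE_{\D_+}(f)+\tau^{-1}\cE_{\D_+\cap\{\operatorname{Im}z>\tau\}}(f),\qquad\forall f\in H^1(\D_+).
\end{equation}
Choose an integer $J\geq(\tau\eta)^{-1}$ and a small $r_0$, and put $r_j=(\tau/8)^jr_0$. For each $j=1,\dots,J$, Lemma \ref{packing} gives $m$ packings with radii in $[r_j/4,2r_j]$. Call all these packings $\cP_1,\dots,\cP_n$, where $n=mJ$. The function
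$$
\omega=\frac1n\sum_{i=1}^n\sum_{D\in\cP_i}\one_{D^\rho}
$$
satisfies $\omega\leq1$ on $\Sigma$ and $\omega\geq1-\frac1m$ on $\partial\Sigma$.

On the Cameron--Martin space of $X$, consider the quadratic form
$$
\mathcal Q(f)=\frac1n\sum_{i=1}^n\ \sum_{D=x+r\D_+\in\cP_i}\cE\big(S[f(x+r\,\cdot)]\big).
$$
It has finite trace, because $S$ is Hilbert--Schmidt and the sum is finite. To bound its norm, apply \eqref{deep} to each term.

The half-disks of one packing are disjoint, so the first terms contribute at most $\eta\,\cE(f)$. For a half-disk at scale $j$, the second term involves only points whose distance to $\partial\Sigma$ lies in $(2r_{j+1},2r_j)$. These $J$ bands are disjoint, and each is used by $m$ of the $mJ$ packings. Therefore
$$
\mathcal Q(f)\leq\Big(\eta+\frac1{\tau J}\Big)\cE(f)\leq\frac{\epsilon}{4\kappa}\,\cE(f).
$$
The random variable
$$
\mathcal Q(X)=\frac1n\sum_{i=1}^n\sum_{D\in\cP_i}\cE(S\fh_D)
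$$
can thus be written as $\sum_l\lambda_lN_l^2$. Here the $N_l$ are independent standard Gaussian variables, $\sum_l\lambda_l<\infty$, and $0\leq\lambda_l\leq\epsilon/(4\kappa)$. Hence
\begin{equation}\label{quad}
\E\big[e^{\kappa\mathcal Q(X)/\epsilon}\big]<\infty .
\end{equation}

\medskip
\noindent\emph{Step 3: averaging.}
By \eqref{onedisk} and the independence of the fields $X_D$ within one packing,
$$
\sup_c\E\Big[\exp\Big(-\sum_{D\in\cP_i}\big(V^2_{D^\rho}(\phi+c)+\kappa\,\cE(S\fh_D)\big)\Big)\Big]\leq\prod_{D\in\cP_i}C_D<\infty .
$$
By the choice of $m$,
$$
\frac1n\sum_{i=1}^n\sum_{D\in\cP_i}V^2_{D^\rho}=\int_\Sigma\omega\,\dd A+\int_{\partial\Sigma}\omega\mu^{(2)}\,\dd L\leq V^3 .
$$
Convexity of the exponential now gives $\sup_c\E[e^{-V^3(\phi+c)-\kappa\mathcal Q(X)}]<\infty$. By Lemma \ref{slack} and Hölder's inequality,
$$
\E\big[e^{-V^4(\phi+c)}\big]\leq\E\big[e^{-V^3(\phi+c-b)-\kappa\mathcal Q(X)}\big]^{1-\epsilon}\,\E\big[e^{\kappa\mathcal Q(X)/\epsilon}\big]^\epsilon .
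$$
In view of \eqref{quad}, we conclude that $\sup_c\E[e^{-V^4(\phi+c)}]<\infty$.

\medskip
\noindent\emph{Step 4: decay in $c$.}
Let $b_2,\epsilon_2$ be given by Lemma \ref{slack} for $\mu^{(4)}<\mu^{(5)}$. Put $q=(1-\epsilon_2/2)^{-1}$ and $\lambda=q(1-\epsilon_2)<1$. Since $q\epsilon_2=2(1-\lambda)$, Hölder's inequality gives
$$
\E\big[e^{-qV^5(\phi+c)}\big]\leq\E\big[e^{-V^4(\phi+c-b_2)}\big]^\lambda\,\E\big[\exp(-2e^{\gamma c}A_\phi(\Sigma))\big]^{1-\lambda}.
$$
The area has all negative moments, and \eqref{Lq} follows. \qed

\section{The trace formula}\label{sec5}

This section gives a rigorous version of the Cardy condition for relative partition functions, as formulated in \cite[Sections 7 and 8]{Teschner} following Al.~Zamolodchikov.

Consider the flat cylinder $(\R/t\mathbb Z)\times[0,\pi]$ without insertions. Let $\LL_t$ be the law of $X+c$ under $\dd c\otimes\P$. We write $A$ for the total area, $L_1,L_2$ for the lengths of the two boundary circles, and
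$$
L=L_1+L_2,\qquad V^\mu=A+\mu_1L_1+\mu_2L_2 .
$$

\subsection{The annulus formula}

For $a\in\C\setminus(-\infty,-\mu_c]$ and $P>0$, put
$$
u(a,P)=\cosh(2\vartheta P/\gamma),\qquad\text{where }a=\mu_c\cos\vartheta,\quad|\operatorname{Re}\vartheta|<\pi .
$$
This expression is even in $\vartheta$, so it is holomorphic in $a$. Locally uniformly in $a$, both $u-1$ and $\partial_au$ are $O(P^2e^{CP})$. For $a=\mu_c\cosh y$ we have $u(a,P)=\cos(2yP/\gamma)$. Put also
$$
\sigma_t(P)=\frac{e^{-\pi^2P^2/t}}{\sinh(\pi\gamma P/2)\sinh(2\pi P/\gamma)} .
$$
We often omit the argument $P$.

\begin{theorem}[{Wu \cite[Theorem 1.3]{Wu}}]\label{wu}
For every $\gamma\in(0,2)$ and $t>0$, there is a constant $C(t)$ such that
$$
\LL_t\big[L_1L_2e^{-V^\mu}\big]=C(t)\int_0^\infty\partial_au(\mu_1)\,\partial_au(\mu_2)\,\sigma_t\,\dd P,\qquad\forall\mu_1,\mu_2>0 .
$$
\end{theorem}

In \cite{Wu} the annulus is $\{e^{-2\pi^2/t}\leq|z|\leq1\}$, and the result is written with the disk one-point function $U_{\mathrm{FZZ}}(Q\pm iP)$ of \cite{FZZ,ARS}. Up to a constant and a phase that cancels in the product, this function equals $\Gamma(1\pm\frac{i\gamma P}{2})\Gamma(\pm\frac{2iP}{\gamma})\,u(\mu_i,P)$. The reflection formula for $\Gamma$ gives the form above.

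We integrate this formula and determine $C(t)$. For zero bulk cosmological constant, the analogous constant was determined in \cite{ARS2}.

\begin{lemma}\label{annulus}
For $a\in\R$, the integral $\LL_t[Le^{-A-aL}]$ is finite if and only if $a>-\mu_c$. Moreover, for $\mu,\mu'\in(-\mu_c,\infty)^2$,
\begin{equation}\label{diff}
\LL_t\big[e^{-V^\mu}-e^{-V^{\mu'}}\big]=2\pi\int_0^\infty\big(u(\mu_1)u(\mu_2)-u(\mu_1')u(\mu_2')\big)\,\sigma_t\,\dd P .
\end{equation}
\end{lemma}

\begin{proof}
Integrate Theorem \ref{wu} over a rectangle $[a,a']\times[\mu_2,M]$ in $(0,\infty)^2$, and let $M\to\infty$. The function $(u(a)-u(a'))\sigma_t$ is integrable, so the term containing $u(M)$ vanishes by the Riemann--Lebesgue lemma. Using monotone convergence on the left, we get
\begin{equation}\label{single}
\LL_t\big[e^{-A-\mu_2L_2}(e^{-aL_1}-e^{-a'L_1})\big]=C(t)\int_0^\infty\big(u(a)-u(a')\big)u(\mu_2)\,\sigma_t\,\dd P .
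\end{equation}

Take $a=\mu_c\cosh y$ and $a'=\mu_c\cosh(y+1)$, and let $y\to\infty$. On the left, replace the variable $c$ by $x=aL_1$. By dominated convergence the limit is
$$
\frac2\gamma\int_0^\infty(e^{-x}-e^{-ex})\frac{\dd x}{x}=\frac2\gamma .
$$
On the right, $u(\mu_2)\sigma_t-(\pi P)^{-2}$ is integrable on $(0,\infty)$. By the Riemann--Lebesgue lemma, the integral differs by $o(1)$ from
$$
\int_0^\infty\frac{\cos(2yP/\gamma)-\cos(2(y+1)P/\gamma)}{\pi^2P^2}\,\dd P=\frac1{\pi\gamma}.
$$
Hence $C(t)=2\pi$. Changing one coordinate at a time in \eqref{single}, we obtain \eqref{diff} for positive $\mu,\mu'$.

Differentiating along the diagonal gives
$$
\LL_t\big[Le^{-A-aL}\big]=-4\pi\int_0^\infty u(a)\,\partial_au(a)\,\sigma_t\,\dd P,\qquad a>0 .
$$
The left side is the Laplace transform of a positive measure. The right side is holomorphic on $\C\setminus(-\infty,-\mu_c]$. By Landau's theorem, the left side is finite and the identity holds for all $a>-\mu_c$. For $|a|<\mu_c$ we have
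$$
-\partial_au(a)=\frac{2P\sinh(2\theta(a)P/\gamma)}{\gamma\mu_c\sin\theta(a)} .
$$
So the right side tends to $+\infty$ as $a\downarrow-\mu_c$, and the first assertion follows by monotonicity.

Finally, for $\mu,\mu'$ in a compact subset of $\{\operatorname{Re}>-\mu_c\}^2$, we have $|e^{-V^\mu}-e^{-V^{\mu'}}|\leq CLe^{-A-aL}$ for some $a>-\mu_c$. Both sides of \eqref{diff} are therefore holomorphic in this region, and they agree there.
\end{proof}

\subsection{Stability of unmarked points}

Under $\LL_t$, let $c_0$ be the mean of the field on $\{0\}\times[0,\pi]$.

\begin{lemma}\label{weights}
Suppose that the types $(0,a_i,a_i)$ are stable and $\mu_i>a_i$ for $i=1,2$. Then
$$
\LL_t\big[w(c_0)^{-2}e^{-V^\mu}\big]+\LL_t\big[w(c_0)^2\min(1,L)\,e^{-V^\mu}\big]<\infty .
$$
\end{lemma}

\begin{proof}
We have $c_0=c+N$, where $N$ is a Gaussian linear functional of $X$. Hence $w(c_0)^{\pm1}\leq w(c)^{\pm1}w(N)$. For every $r<\infty$, the $L^r(\P)$ norm of $\min(1,L)$ decays exponentially as $c\to-\infty$. Apply Theorem \ref{localization} on the cylinder and Hölder's inequality at fixed $c$, and then integrate over $c$.
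\end{proof}

\begin{corollary}\label{unmarked}
If $\mu_1,\mu_2\geq-\mu_c$, then $\|T^\mu_t\|\leq e^{tQ^2/4}$ for all $t$, so $(0,\mu)$ is stable. If $a<-\mu_c$, then $(0,a,a)$ is not stable.
\end{corollary}

\begin{proof}
Let $a>-\mu_c$. We have $e^{-A-aL}\leq C+Le^{-A-aL}$. By Lemma \ref{annulus}, the hypothesis of Proposition \ref{necessary} therefore holds on the cylinder with $\mu_B=a$. Proposition \ref{schur} with $\beta=0$ gives $\|T_t^{(a,a)}\|\leq e^{tQ^2/4}$. Monotonicity in $\mu$ and monotone convergence yield the first assertion.

Suppose that $(0,a,a)$ is stable for some $a<-\mu_c$, and choose $a'\in(a,-\mu_c)$. Then
$$
Le^{-A+\mu_cL}\leq C\min(1,L)\,e^{-A-a'L}.
$$
The right side is $\LL_t$-integrable by Lemma \ref{weights}. This contradicts Lemma \ref{annulus}.
\end{proof}

\subsection{Relative traces}

\begin{proposition}\label{trace}
For $\mu,\mu'\in(-\mu_c,\infty)^2$ and $t>0$, the operator $T^\mu_t-T^{\mu'}_t$ is trace class, and
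$$
\Tr\big(T^\mu_t-T^{\mu'}_t\big)=\frac{\sqrt{\pi/t}}{\prod_{n\geq1}(1-e^{-nt})}\int_0^\infty\big(u(\mu_1)u(\mu_2)-u(\mu_1')u(\mu_2')\big)\,\sigma_t\,\dd P .
$$
\end{proposition}

\begin{proof}
By comparing both pairs with a common upper bound, we may assume that $\mu\leq\mu'$. Write $U=T^\mu_{t/2}$ and $U'=T^{\mu'}_{t/2}$. Let $k\geq k'$ be their kernels, and put $k^\circ=k^\circ_{t/2}$.

Expand the field on the cylinder in the functions $\cos(ny)$. The zero mode is a Brownian bridge with a Lebesgue starting point. The other modes are independent periodic Ornstein--Uhlenbeck processes. Thus, by \eqref{zt}, $\zeta_t\LL_t$ is the measure on loops of length $t$ of the process $\xi$. Under this measure, $(\xi_0,\xi_{t/2})$ has law $(k^\circ)^2\,\sm\otimes\sm$, and the two halves of the loop are conditionally independent bridges. In particular, the conditional expectation of $e^{-V^\mu}$ is $(k/k^\circ)^2$.

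Since $(k-k')^2\leq k^2-k'^2$, we obtain
\begin{align*}
\|w^{-1}U'\|_{\mathrm{HS}}^2\leq\|w^{-1}U\|_{\mathrm{HS}}^2&=\zeta_t\,\LL_t\big[w(c_0)^{-2}e^{-V^\mu}\big],\\
\|w(U-U')\|_{\mathrm{HS}}^2&\leq\zeta_t\,\LL_t\big[w(c_0)^2(e^{-V^\mu}-e^{-V^{\mu'}})\big].
\end{align*}
We have $e^{-V^\mu}-e^{-V^{\mu'}}\leq C\min(1,L)e^{-V^\mu}$. So both quantities are finite, by Corollary \ref{unmarked} and Lemma \ref{weights}. It follows that
$$
U^2-U'^2=(Uw^{-1})\big(w(U-U')\big)+\big((U-U')w\big)(w^{-1}U')
$$
is a sum of products of Hilbert--Schmidt operators. Its trace is
$$
\iint(k^2-k'^2)\,\dd\sm\,\dd\sm=\zeta_t\,\LL_t\big[e^{-V^\mu}-e^{-V^{\mu'}}\big].
$$
We conclude with \eqref{diff} and \eqref{zt}.
\end{proof}

\section{Spectrum, convergence and tail estimates}\label{sec6}

\subsection{Proof of Theorem \ref{spec}}

Boundedness for $\mu_1,\mu_2\geq-\mu_c$ is contained in Corollary \ref{unmarked}. Conversely, suppose that $T^\mu$ is bounded and, say, $\mu_1<-\mu_c$. Then $(\beta,\mu)$ is stable when $\beta$ is sufficiently negative. Choose $\mu'>\mu$ with $\mu_1'<-\mu_c$. By Proposition \ref{uniform}, $\exp(-V^{\mu'}_{\D_+}(c+h-\beta\ln|\cdot|))$ is integrable for every $c$.

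The proof of Proposition \ref{necessary} applies without change to this field and to a small half-disk centered at $\frac12$. Together with Proposition \ref{schur}, it shows that $(0,\mu_1',\mu_1')$ is stable. This contradicts Corollary \ref{unmarked}.

From now on let $\mu_1,\mu_2>-\mu_c$.

\medskip
\noindent\emph{Proof of (i) and (iii).}
The operators $T^\mu_t$ form a self-adjoint semigroup with $\|T^\mu_t\|\leq e^{tQ^2/4}$. For continuous $f\geq0$ in $L^2(\sm)$, Fatou's lemma gives $\liminf_{t\to0}\langle f,T^\mu_tf\rangle\geq\|f\|^2$. Together with the norm bound, this implies $T^\mu_tf\to f$. Such functions span a dense subspace, so the semigroup is strongly continuous. This proves (i). Assertion (iii) follows from Proposition \ref{trace} and the theorems of Weyl and Kato--Rosenblum.

\medskip
\noindent\emph{Proof of (ii).}
Take $\mu'=(\mu_c,\mu_c)$, so that $u(\mu_i')=1$ and $\|T^{\mu'}\|\leq1$. Write $\theta_i=\theta(\mu_i)$ and
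$$
p_n=\frac{Q-\beta_*-n\gamma}{2}=\frac{\theta_1+\theta_2}{\pi\gamma}-\frac Q2-\frac{n\gamma}{2}.
$$
We claim that, uniformly in $P>0$,
\begin{equation}\label{expand}
\frac{u(\mu_1)u(\mu_2)-1}{\sinh(\pi\gamma P/2)\sinh(2\pi P/\gamma)}=\sum_{n\geq0:\ p_n>0}e^{2\pi p_nP}+O(1).
\end{equation}
All terms are bounded for $P\leq1$. For $P\geq1$ we use
$$
\frac1{\sinh(\pi\gamma P/2)\sinh(2\pi P/\gamma)}=4e^{-\pi QP}\sum_{n,l\geq0}e^{-\pi\gamma nP-4\pi lP/\gamma}.
$$
If $p_0\leq0$, the claim follows from $|u(\mu_i)|\leq e^{2\theta_iP/\gamma}$. If $p_0>0$, then $\theta_1+\theta_2>\pi$, so both angles lie in $(0,\pi)$ and
$$
4u(\mu_1)u(\mu_2)=e^{2(\theta_1+\theta_2)P/\gamma}+O(e^{2\pi P/\gamma}).
$$
The error term contributes $O(1)$ because $2/\gamma<Q$. The terms with $l\geq1$ contribute $O(1)$ because $p_0<2/\gamma$. This proves \eqref{expand}.

For $p>0$ we have
$$
\sqrt{\pi/t}\int_0^\infty e^{2\pi pP-\pi^2P^2/t}\,\dd P=e^{p^2t}+O(1).
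$$
We also have $\prod_{n\geq1}(1-e^{-nt})^{-1}=\sum_{N\geq0}\mathsf p(N)e^{-Nt}$. Proposition \ref{trace} therefore gives
\begin{equation}\label{asym1}
\Tr\big(T^\mu_t-T^{\mu'}_t\big)=\sum_{n:\ p_n>0}\ \sum_{0\leq N<p_n^2}\mathsf p(N)\,e^{t(p_n^2-N)}+O(1),\qquad t\to\infty .
\end{equation}

By Weyl's theorem, the spectrum of $T^\mu$ in $(1,\infty)$ consists of isolated eigenvalues of finite multiplicity. List them with multiplicity as $e^{E_j}$. Fix $\epsilon>0$, and let $T_-$ be $T^\mu$ multiplied by its spectral projection on $[0,e^\epsilon]$. Then $T^\mu-T_-$ has finite rank, so $T_--T^{\mu'}$ is trace class. A telescoping sum bounds the trace norm of $T_-^k-(T^{\mu'})^k$ by $Cke^{\epsilon k}$. Hence, for integers $k\to\infty$,
\begin{equation}\label{asym2}
\Tr\big(T^\mu_k-T^{\mu'}_k\big)=\sum_{j:\ E_j>\epsilon}e^{kE_j}+O(ke^{\epsilon k}).
\end{equation}

Comparing \eqref{asym1} and \eqref{asym2}, the exponents larger than $\epsilon$ must agree, and so must their coefficients. Since $\epsilon$ is arbitrary, the $E_j$ are exactly the positive numbers $p_n^2-N$ with $p_n>0$, each repeated $\mathsf p(N)$ times. The corresponding eigenvalues of $H_\mu$ are
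$$
\frac{Q^2}{4}-p_n^2+N=\Delta_{\beta_*+n\gamma}+N .
$$
This proves (ii). \qed

\subsection{Proof of Theorem \ref{main}}

We prove two statements that hold for every $s$.
\begin{itemize}
\item[(a)] If $\min\mu_B>-\mu_c$ and \eqref{seiberg} holds, then $\E[e^{-V^{\mu_B}(\phi+c)}]\leq C_k\min(1,e^{-kc})$ for every $k\geq0$.
\item[(b)] If $\E[e^{-V^{\mu_B}(\phi+c)}]<\infty$ for almost every $c$, then $\min\mu_B\geq-\mu_c$. If in addition $\min\mu_B>-\mu_c$, then \eqref{seiberg} holds.
\end{itemize}
In view of \eqref{corr}, they imply the theorem.

By Theorem \ref{spec}, a type $(\beta,\mu)$ with $\beta<Q$ and $\mu_1,\mu_2>-\mu_c$ is stable if and only if $\beta\leq\beta_*(\mu)$. If $\beta=\beta_*(\mu)$, then $e^{p^2}$ is an eigenvalue of $T^\mu$.

For (a), the continuity of $\beta_*$ gives $\delta>0$ such that $\mu_B-\delta$ still satisfies the hypotheses. Unmarked points have weight $0<\gamma<\beta_*$. Thus all types for $\mu_B-\delta$ are stable, and Theorem \ref{localization} applies.

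For (b), Propositions \ref{necessary} and \ref{schur} show that every type $(\beta,\mu)$ is stable and that $e^{p^2}$ is not an eigenvalue of $T^\mu$. At unmarked points, Corollary \ref{unmarked} then gives $\mu_B\geq-\mu_c$. If $\min\mu_B>-\mu_c$, the description of stable types above gives $\beta_j<\beta_*(\mu_j^-,\mu_j^+)$ at each marked point. \qed

\subsection{Proof of Theorem \ref{iso}}

The ratio $\cI$ is unchanged when a constant is added to the field. Applying \eqref{CM} with the shifts $\pm f$ and with $q$ close to $1$, we see that the critical value of $\lambda$ does not depend on $f$. So let $f=0$ and write $\cI=\cI_\phi$.

For $\lambda>0$, let $V_\lambda$ be the potential with $\mu_B=-2\sqrt\lambda$. For $-\mu_c<\mu_B<0$, the inequality $\beta<\beta_*(\mu_B,\mu_B)$ reads
$$
\theta(\mu_B)<\pi-\frac{\pi\gamma}{4}(\beta-\gamma).
$$
Since $\frac{\pi\gamma}{4}(\bar\beta-\gamma)\in[0,\frac\pi2)$, the hypotheses of (a) hold if and only if $\lambda<\lambda_*$. Define $c_*$ by $e^{\gamma c_*/2}=\sqrt\lambda\,L_\phi(\partial\Sigma)/A_\phi(\Sigma)$. Then
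\begin{equation}\label{square}
-V_\lambda(\phi+c)=\lambda\,\cI\,\Big(1-\big(e^{\gamma(c-c_*)/2}-1\big)^2\Big).
\end{equation}

Suppose that $\E[e^{\lambda\cI}]<\infty$ for some $\lambda>\lambda_*$. Decreasing $\lambda$ slightly if necessary, we may assume that $2\sqrt\lambda\neq\mu_c$. By \eqref{square}, $\E[e^{-V_\lambda(\phi+c)}]$ is finite for all $c$. This contradicts (b).

Now let $0<\lambda_1<\lambda_2<\lambda<\lambda_*$. Restricting the integral to a small fixed interval around $c_*$ and using \eqref{square}, we get
$$
w(c_*)^{-2}e^{\lambda_2\cI}\leq C\int_\R w(c)^{-2}e^{-V_\lambda(\phi+c)}\,\dd c .
$$
The right side has finite expectation by (a). The variable $c_*$ has moments of all orders, because the area and the length have positive and negative moments. Hölder's inequality gives $\E[e^{\lambda_1\cI}]<\infty$. \qed

\section{Appendix}

\subsection{Two elementary lemmas}

\begin{lemma}\label{packing}
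Let $m\geq1$ and $\rho=1-\frac1{12m}$. For every sufficiently small $r$, there are $m$ packings with radii in $[r/4,2r]$ such that each boundary point lies in a core for at least $m-1$ of them.
\end{lemma}

\begin{proof}
Take an interval of length $r$ centered at each marked boundary point. Divide the rest of $\partial\Sigma$ into intervals with lengths in $[r,2r]$. For small $r$, no two marked intervals are adjacent.

For $i=1,\dots,m$, move every endpoint by $ir/(4m)$. The endpoints of a marked interval move away from its center, and all other endpoints move in the positive direction. The new intervals have lengths in $[r/2,5r/2]$, and each marked point is still a midpoint. The half-disks having these intervals as diameters form the $i$-th packing.

A boundary point missed by the cores of a packing lies within $\frac54(1-\rho)r<\frac r{8m}$ of one of its endpoints. Endpoints of different packings are at least $\frac r{4m}$ apart. Hence no point is missed twice.
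\end{proof}

The second lemma is a form of Ehrling's lemma.

\begin{lemma}\label{ehrling}
Let $S$ be a compact operator from $H^1(\D_+)/\R$ to a Hilbert space. For every $\eta>0$ there is $\tau\in(0,1)$ such that
$$
\|Sf\|^2\leq\eta\,\cE_{\D_+}(f)+\tau^{-1}\cE_{\D_+\cap\{\operatorname{Im}z>\tau\}}(f),\qquad\forall f\in H^1(\D_+).
$$
\end{lemma}

\begin{proof}
Otherwise, for each $k\geq2$ there is $f_k$ of energy $1$ that violates the inequality with $\tau=1/k$. Then $\|Sf_k\|^2>\eta$, and the energy of $f_k$ on $\{\operatorname{Im}z>1/k\}$ is at most $\|S\|^2/k$. Hence $\nabla f_k\to0$ weakly in $L^2(\D_+)$. Compactness gives $Sf_k\to0$, a contradiction.
\end{proof}

\subsection{Classical results}

\emph{Cameron--Martin inequality.} Let $Y$ be a GFF, let $f$ belong to its Cameron--Martin space, and let $F\geq0$ and $q>1$. The Cameron--Martin formula and Hölder's inequality give
\begin{equation}\label{CM}
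\E[F(Y+f)]\leq\E[F(Y)^q]^{1/q}\exp\Big(\frac{\cE(f)}{2(q-1)}\Big).
\end{equation}

\emph{Nelson's inequality} \cite{Nelson}. Let $(N_n,N_n')$ be independent pairs of jointly Gaussian standard variables, with correlations in $[0,\frac12]$. For $f,g\geq0$,
\begin{equation}\label{nelson}
\E[f(N)g(N')]\leq\E[f(N)^{3/2}]^{2/3}\,\E[g(N')^{3/2}]^{2/3}.
\end{equation}

\emph{Schur test.} If $T$ has a symmetric nonnegative kernel, and $T\Psi\leq\lambda\Psi$ for a function with $0<\Psi<\infty$ almost everywhere, then $\|T\|\leq\lambda$ on $L^2$.

\emph{Perron--Frobenius theorem} \cite[Section XIII.12]{RS}. Let $T$ be a bounded nonnegative self-adjoint operator with an almost everywhere positive kernel. If $\|T\|$ is an eigenvalue, then it is simple and has an almost everywhere positive eigenfunction.

\emph{Theorems of Weyl and Kato--Rosenblum} \cite[Sections XIII.4 and XI.3]{RS}. Two bounded self-adjoint operators whose difference is trace class have the same essential spectrum, and their absolutely continuous parts are unitarily equivalent.

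\emph{Landau's theorem} \cite[Chapter II, Section 5]{Widder}. If the Laplace transform of a positive measure on $[0,\infty)$ has a finite abscissa of convergence $a_0$, then it has no holomorphic extension to a neighborhood of $a_0$.

\end{document}
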